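\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\1}{\mathbf{1}}
\newcommand{\subs}{\subseteq}
\newcommand{\dist}{\operatorname{dist}}
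\numberwithin{equation}{section}

\title{Simplex--center configurations in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rho$ be the metric on $\R^n$ defined by a positive-definite, convex, non-singular form of even degree $r\geq4$. Magyar showed that sets of positive upper density contain $\rho$-isometric copies of all large dilates of a regular simplex with $m$ vertices, together with their barycenters, if $n>\binom m2(r-1)2^{r-1}$. We prove this for every regular simplex if $n\geq 2m-2$, and for every simplex outside a proper algebraic set in the optimal range $n\geq\max(2,m-1)$. An exceptional set is necessary in that range. The method also removes the extra dimension from Bourgain's simplex theorem. In particular, a planar set of positive upper density contains congruent copies of all large dilates of any non-degenerate triangle.
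\end{abstract}

\maketitle

\section{Introduction.}

The Euclidean Ramsey theory of Erd\H{o}s et al.\ \cite{EGRSS} has a density counterpart. There one looks for all large dilates of a finite configuration in a measurable set $A\subs\R^n$ whose upper Banach density
\[
\overline d(A):=\limsup_{N\to\infty}\,\sup_{x\in\R^n}N^{-n}\,|A\cap(x+[0,N]^n)|
\]
is positive. Bourgain \cite{Bourgain} found them for non-degenerate simplices with $m$ vertices when $n\geq m$, and Graham \cite{Graham} showed that no such theorem holds for a non-spherical configuration. Cook, Magyar and Pramanik \cite{CMP} overcame this obstruction for three-term progressions by measuring the gap in an $\ell^p$-norm, $p\neq2$, in large dimensions; see \cite{DK,KS} for later developments. Recently Magyar \cite{Magyar} treated a simplex together with its barycenter. The purpose of this paper is to remove the spare dimensions that these arguments need.

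\subsection{Simplex--center configurations.}
Throughout, $Q$ is a real form of even degree $r\geq4$ on $\R^n$. We assume that it is positive-definite and \emph{non-singular}, meaning that $\nabla Q$ has no zero in $\C^n\setminus\{0\}$. If $Q$ is convex then $\rho=Q^{1/r}$ is a norm, but our theorems require neither convexity nor integer coefficients. For $m\geq2$ put $E=\binom m2$ and
\[
H:=\Big\{v\in(\R^n)^m:\ \sum_{i=1}^m v_i=0\Big\},\qquad
\Phi:H\to\R^E,\quad \Phi(v):=\big(Q(v_i-v_j)\big)_{i<j}.
\]
Following \cite{Magyar}, a centered simplex $\De_o\in H$ is \emph{$Q$-regular} if $d\Phi(\De_o)$ has rank $E$. We say that $\De_o$ has the \emph{large dilates property} if for every measurable $A\subs\R^n$ with $\overline d(A)>0$ there is $\la_0$ such that, for every $\la\geq\la_0$, there are $z\in\R^n$ and $v\in H$ with
\[
z,\ z+v_1,\ldots,z+v_m\in A,\qquad \Phi(v)=\la^r\Phi(\De_o).
\]
Theorem 1.2 of \cite{Magyar} gives this property for affinely independent $Q$-regular simplices when $n>E(r-1)2^{r-1}$. Our main result is the following.

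\begin{thm}\label{thm:main}
Let $Q$ be as above and let $m\geq2$.
\begin{enumerate}
\item[(i)] If $n\geq 2m-2$, every $Q$-regular simplex $\De_o\in H$ has the large dilates property.
\item[(ii)] If $n\geq\max(2,m-1)$, there is a proper algebraic subset $\cZ\subset H$ such that every $\De_o\in H\setminus\cZ$ has the large dilates property.
\end{enumerate}
\end{thm}

Neither bound depends on the degree. For a triangle in the $\ell^4$-metric, the condition $n\geq73$ of \cite{Magyar} becomes $n\geq4$, and $n\geq2$ for almost every triangle. For $m=2$ we obtain three-term progressions with prescribed gap in every dimension $n\geq 2$.

The range in (ii) is best possible. There are no affinely independent simplices if $n<m-1$, and for $n=1$ the set $\{x:\dist(x,\Z)<1/4\}$ misses all distances in $\Z+\frac12$. We show in Section~\ref{sec:exceptional} that $\cZ$ must sometimes contain affinely independent simplices. We do not decide what happens for $Q$-regular simplices in $\cZ$ when $m-1\leq n\leq 2m-3$, and we do not consider the lattice results of \cite{Magyar}.

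\subsection{The Euclidean metric.}
The same method gives Bourgain's theorem in the dimension of the simplex itself.

\begin{thm}\label{thm:bourgain}
Let $n\geq2$, let $\De\subset\R^n$ consist of $n+1$ affinely independent points, and let $A\subs\R^n$ be measurable with $\overline d(A)>0$. Then $A$ contains a rotated and translated copy of $\la\De$ for all sufficiently large $\la$.
\end{thm}

As far as we know, this was open for every $n\geq2$. The weaker statement, in which the copy is only required to lie in a small neighborhood of $A$, is due to Furstenberg, Katznelson and Weiss \cite{FKW} for planar triangles and to Ziegler \cite{Ziegler} in general.

\subsection{Curves of configurations.}
Both theorems follow from a result on one-parameter families. By a \emph{curve} we mean a map $\ga=(\ga_0,\ldots,\ga_k):I\to(\R^n)^{k+1}$ on an open interval whose coordinates are real-analytic algebraic functions. Its \emph{resonance equations}, for unknown maps $\xi_0,\ldots,\xi_k:\R^n\to\R^n$, are
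\begin{equation}\label{eq:res}
\sum_{i=0}^k\xi_i(x+\ga_i(t))=0,\qquad
\sum_{i=0}^k\xi_i(x+\ga_i(t))\cdot\ga_i'(t)=0.
\end{equation}
Let $\Ga\subs(\R^n)^{k+1}$ be the space of constant solutions.

\begin{defn}\label{def:adm}
A curve with $k\geq2$ is \emph{admissible} if
\begin{enumerate}
\item[(a)] every $\zeta\in\Ga\setminus\{0\}$ has $\zeta_i\neq0$ for all $i$, and
\item[(b)] every solution of \eqref{eq:res} by affine maps is constant.
\end{enumerate}
\end{defn}

If $\xi_i(y)=M_iy+c_i$ is a solution, then
\begin{equation}\label{eq:linearpart}
(M_0h,\ldots,M_kh)\in\Ga\qquad\text{for all }h\in\R^n.
\end{equation}
Thus a curve with $k\geq2$ and $\Ga=0$ is admissible. Subtracting $\ga_0$ from every $\ga_i$ changes neither $\Ga$ nor admissibility, so we may assume $\ga_0=0$ when convenient.

\begin{thm}\label{thm:curve}
Let $\ga$ be admissible, with $\ga(t)\perp\Ga$ for all $t$. If $A\subs\R^n$ is measurable and $\overline d(A)>0$, then for every sufficiently large $\la$ there are $x\in\R^n$ and $t\in I$ such that $x+\la\ga_i(t)\in A$ for $0\leq i\leq k$.
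\end{thm}

In \cite{CMP,Magyar} the high-frequency part of the counting form is controlled by the $U^3$-norm of an oscillating phase, which decays fast enough only in large dimensions. We use a compactness argument instead. If a single frequency scale contributes, then by induction on $k$ the defect measures of the functions produce a measurable solution of \eqref{eq:res} on a set of positive measure. We show that such solutions are trivial. This gives no rate of decay, but $L^p$-improving estimates allow us to sum over the scales without one.

Several ideas come from earlier work. Defect measures are due to Tartar \cite{Tartar} and G\'erard \cite{Gerard}, and Joly, M\'etivier and Rauch \cite{JMR} applied them to trilinear interactions in the plane. Christ \cite{Christ} reduced trilinear smoothing estimates to functional equations for local frequencies; see also \cite{CDR}. Induction on the number of functions is familiar from the work of Peluse \cite{Peluse} on polynomial progressions. The majority argument in Section~\ref{sec:resonance} is modeled on the self-correction of Blum, Luby and Rubinfeld \cite{BLR}.

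We write $e(s)=e^{2\pi is}$. Implied constants may depend on the curve and on fixed cut-off functions.

\section{The exceptional set}\label{sec:exceptional}

The following tetrahedron was shown in \cite[Proposition 3.3]{Magyar} to be affinely independent but not regular. In low dimensions the conclusion of Theorem~\ref{thm:main} fails for it.

\begin{prop}
Let $3\leq n\leq5$, $Q(x)=\sum x_\nu^4$ and $c=2^{-1/3}$. The centered translate of the tetrahedron with vertices $0$, $(1,-c,-c)$, $(-c,1,-c)$, $(-c,-c,1)$ in $\R^3\subs\R^n$ does not have the large dilates property.
\end{prop}

\begin{proof}
We claim that for $x\in\R^3$
\begin{equation}\label{eq:extremal}
\sum_{i<j}(x_i-x_j)^4\leq2(1+c)^3\sum_i x_i^4,
\end{equation}
with equality only for multiples of permutations of $(1,-c,-c)$. Write $x_i=\bar x+y_i$ with $\sum y_i=0$. The left side is $\frac92(\sum y_i^2)^2$, and $\sum x_i^4-4\bar x\sum y_i^3$ depends only on $\bar x$ and $\sum y_i^2$. If $\bar x=0$, the ratio of the two sums in \eqref{eq:extremal} is $9<2(1+c)^3$. Otherwise, at a maximum of this ratio $\sum y_i^3$ is extremal on a circle, so two of the $y_i$ coincide. For $x=(a,b,b)$ the claim is H\"older's inequality.

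Let $p_0,\ldots,p_3$ be an isometric copy of the $\la$-dilate. Then $\sum_{1\leq i<j}Q(p_i-p_j)=2(1+c)^3\sum_i Q(p_i-p_0)$, so equality holds in \eqref{eq:extremal} in each coordinate. Hence the $\nu$-th coordinates of $p_1-p_0,p_2-p_0,p_3-p_0$ form $s_\nu$ times a permutation of $(1,-c,-c)$. Let $\si_i$ be the sum of $s_\nu^4$ over those $\nu$ for which the entry $1$ is in place $i$. The equations $\si_i+c^4\sum_{j\neq i}\si_j=\la^4(1+2c^4)$ give $\si_i=\la^4$. As $n\leq5$, one of these three sums has a single term, so some $p_i-p_0$ has a coordinate $\pm\la$. For $\la\in\Z+\frac12$ this cannot happen in the set $\{x:\dist(x_\nu,\Z)<1/4\text{ for all }\nu\}$.
\end{proof}

\begin{rem}
Our set $\cZ$ can also contain regular simplices. For small $\eps>0$, take $Q(z)=|z|^6+\eps\operatorname{Re}z^6$ on $\C=\R^2$. The copies of an equilateral triangle satisfy the linear relation $v_2=e(1/3)v_1$, so Definition~\ref{def:adm}(a) fails. This case seems to require quadratic Fourier analysis.
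\end{rem}

\section{Non-resonance with respect to the form $Q$.}

For a real $n\times n$ matrix $M$ and $c\in H$, define a $1$-form on $H$ by
\[
\al_{M,c}:=\sum_{i=1}^m(Mv_i+c_i)\cdot dv_i.
\]

\begin{defn}
A $Q$-regular $\De\in H$ is \emph{non-resonant} if no form $\al_{M,c}$ with $(M,c)\neq0$ vanishes identically near $\De$ on the manifold $\{\Phi=\Phi(\De)\}$.
\end{defn}

\begin{lem}\label{lem:sphere}
Let $n\geq2$, $\ell>0$ and $S=\{y\in\R^n:Q(y)=\ell\}$.
\begin{enumerate}
\item[(a)] If $(My+c)\cdot dy$ vanishes on a non-empty open subset of $S$, then $M=0$ and $c=0$.
\item[(b)] For a subspace $G\neq0$, the set $\{y\in S:\nabla Q(y)\in G\}$ has dimension less than $\dim G$.
\item[(c)] The Hessian $\nabla^2Q(y)$ is non-degenerate on $T_yS$ for $y$ in a dense open subset of $S$.
\end{enumerate}
\end{lem}

\begin{proof}
By non-singularity, $\nabla Q:\C^n\to\C^n$ has finite fibers and the $\partial_aQ$ are pairwise coprime. Hence $(\nabla Q)^{-1}(G)$ is a cone of dimension at most $\dim G$, which gives (b). Also $\det\nabla^2Q\not\equiv0$. Since $\nabla^2Q(y)y=(r-1)\nabla Q(y)$, the splitting $\R y\oplus T_yS$ is orthogonal for the Hessian, and (c) follows.

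In (a) the form vanishes on all of the connected analytic manifold $S$. By the symmetry $y\mapsto-y$, so do $c\cdot dy$ and $My\cdot dy$. Thus $c=0$, and $(My)_a\,\partial_bQ=(My)_b\,\partial_aQ$ identically. So $\partial_aQ$, which has degree $r-1>1$, divides $(My)_a$. Hence $M=0$.
\end{proof}

\subsection{Regular simplices.}

\begin{prop}\label{prop:regular}
If $n\geq2m-2$, every $Q$-regular simplex is non-resonant.
\end{prop}

\begin{proof}
Suppose that $\al_{M,c}$ vanishes near $\De$. Let $X$ be the manifold of all $p=(p_1,\ldots,p_m)\in(\R^n)^m$ near $\De$ with the same values $\ell_{ij}=Q(p_i-p_j)$ as $\De$. We shall shrink $X$ to non-empty open subsets several times. Put $v_i=p_i-\frac1m\sum_jp_j$ and $g_{ij}=\nabla Q(p_i-p_j)=-g_{ji}$. The form $\sum(Mv_i+c_i)\cdot dp_i$ vanishes on $X$. By regularity there are analytic functions $\om_{ij}=\om_{ji}$ on $X$ with
\begin{equation}\label{eq:lagrange}
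Mv_i+c_i=\sum_{l\neq i}\om_{il}\,g_{il}\qquad(1\leq i\leq m).
\end{equation}
Let $G_i$ be the span of the $g_{il}$, $l\neq i$, and let $D_i=G_i^\perp$. We may assume that every subfamily of the $g_{ij}$ has constant rank on $X$. Moving only the vertex $p_l$ within $X$ then traces a manifold $F_l$ with tangent space $D_l$, of dimension at least $n-m+1\geq m-1$. By Lemma~\ref{lem:sphere}(b),
\begin{equation}\label{eq:move}
\text{$g_{jl}$ lies in no fixed subspace of dimension $\leq m-1$ on an open piece of $F_l$.}
\end{equation}
The vectors $g_{ji}$ with $i,j\neq l$ are constant on $F_l$. Hence \eqref{eq:move} shows that for each $j$ the vectors $g_{jl}$, $l\neq j$, are linearly independent.

Fix $i\neq j$. By this independence, an infinitesimal motion of the edge $y=p_i-p_j$ can be extended one vertex at a time. So $y$ is a submersion from $X$ to $S=\{Q=\ell_{ij}\}$; let $X_y$ denote its fibers. We claim that
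\begin{equation}\label{eq:span}
\text{the spaces $D_j$, taken at all points of $X_y$, span $T_yS=g_{ij}^\perp$.}
\end{equation}
Otherwise a fixed vector $\eta\notin\R g_{ij}$ lies in $G_j$ throughout $X_y$. Write $\eta=\sum_la_lg_{jl}$. At a given point, $a_l\neq0$ for some $l\neq i$. Near that point on $F_l\subs X_y$, the vector $g_{jl}$ stays in the span of $\eta$ and the other $g_{jl'}$. This contradicts \eqref{eq:move}.

Differentiate \eqref{eq:lagrange} by moving $p_j$ in a direction $d\in D_j$, and pair the result with $d'\in D_i$. We get
\[
d'\cdot\Big(\om_{ij}\nabla^2Q(y)-\frac1mM\Big)d=0.
\]
Both $D_i$ and $D_j$ lie in $T_yS$, and $\dim D_i+\dim D_j=2(n-m+1)>n-1$. So this bilinear form is degenerate on $T_yS$. By Lemma~\ref{lem:sphere}(c), after shrinking $X$, this leaves only finitely many values of $\om_{ij}$ for each $y$. Shrinking again, we may assume that every $\om_{ij}$ is an analytic function of $p_i-p_j$ alone.

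Since $v_i=\frac1m\sum_l(p_i-p_l)$, equation \eqref{eq:lagrange} now reads
\[
\sum_{l\neq i}\psi_{il}(p_i-p_l)=c_i,\qquad \psi_{il}(y):=\om_{il}(y)\nabla Q(y)-\frac1mMy.
\]
Moving $p_j$ shows that $d\psi_{ij}(y)$ annihilates $D_j$ at every point of $X_y$. By \eqref{eq:span}, $\psi_{ij}$ is locally constant. Thus $\frac1mMy+\psi_{ij}$ is an affine map that is normal to $S$ on an open set. Lemma~\ref{lem:sphere}(a) gives $M=0$ and $\psi_{ij}=0$. This holds for all $i,j$, so $c=0$.
\end{proof}

\subsection{Generic simplices.}

\begin{prop}\label{prop:generic}
Let $n\geq\max(2,m-1)$. The set $\cZ$ of those $\De\in H$ which are either not $Q$-regular or resonant is a proper algebraic subset of $H$.
\end{prop}

\begin{proof}
Note that $\dim H>E$. The signed maximal minors of any $E+1$ columns of the Jacobian of $\Phi$ define a polynomial vector field. These fields $Y_1,Y_2,\ldots$ span $\ker d\Phi$ at regular points and vanish at all other points. By analyticity, $v\in\cZ$ if and only if the equations
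\[
Y_{i_1}\cdots Y_{i_s}\big(\al_{M,c}(Y_{i_0})\big)(v)=0\qquad(s\geq0,\ \text{all }i_0,\ldots,i_s)
\]
have a solution $(M,c)\neq0$. They are linear in $(M,c)$, with coefficients polynomial in $v$. So $\cZ$ is algebraic.

To show that $\cZ\neq H$, put $k=m-1\leq n$ and consider the simplices with vertices $p_j=\eps^{j-1}u_j$ for $1\leq j\leq k$ and $p_m=0$. For $\eps\neq0$, fixing $\Phi$ amounts to fixing
\[
\Phi_\eps(u):=\Big(Q(u_j),\ \ \eps^{i-j}\big(Q(u_i)-Q(u_i-\eps^{j-i}u_j)\big)\ \ (i<j)\Big).
\]
This is a polynomial in $(\eps,u)$. One level set of $\Phi_0$ is
\[
X_0=\{u:\ Q(u_j)=1\text{ for all }j,\ \ \nabla Q(u_i)\cdot u_j=0\text{ for }i<j\}.
\]
On $X_0$ the matrix $(\nabla Q(u_i)\cdot u_j)$ is triangular with diagonal entries $r$. So the $u_j$ are independent, the $\nabla Q(u_j)$ are independent, and $\Phi_0$ is a submersion there. Moreover $X_0$ is an iterated bundle, in which $u_j$ ranges over a sphere of dimension $n-j$. It is connected if $k<n$. If $k=n$ it has two components, distinguished by the sign of $\det(u_1,\ldots,u_n)$.

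Suppose $\cZ=H$, and fix $u^0\in X_0$. For small $\eps>0$ some non-zero $\al_{M,c}$ vanishes near $u^0$ on the level set of $\Phi_\eps$. Writing $c_j'=\eps^{j-1}c_j$, we have
\[
\al_{M,c}=\Big(1-\frac1m\Big)Mu_1\cdot du_1+\sum_{j=1}^kc_j'\cdot du_j+O(\eps|M|).
\]
By the implicit function theorem, these level sets are parametrized over a fixed ball, analytically in $\eps$. Normalize $(M,c')$ and let $\eps\to0$ along a subsequence. Changing notation, we obtain $(M,c_1,\ldots,c_k)\neq0$ with
\begin{equation}\label{eq:limit}
Mu_1\cdot du_1+\sum_{j=1}^kc_j\cdot du_j=0
\end{equation}
near $u^0$ on $X_0$, and hence on the component $X_0'$ containing $u^0$.

This component is preserved by all sign changes $u_j\mapsto\pm u_j$ if $k<n$, and by those with an even number of minus signs if $k=n$. Averaging \eqref{eq:limit} over this group gives $Mu_1\cdot du_1=0$, so $M=0$ by Lemma~\ref{lem:sphere}(a).

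Unless $k=n=2$, the $k$ signs are distinct characters of the group, so each $c_j\cdot u_j$ is constant on $X_0'$. But every $y$ with $Q(y)=1$ occurs as $u_j$. Indeed, for $i<j$ we can choose $u_i$ successively with $\nabla Q(u_i)\cdot y=0$, since an odd function on a sphere of positive dimension has a zero. If $k=n$, we then adjust the orientation by changing the sign of another vector. Hence all $c_j=0$, a contradiction.

If $k=n=2$, then $c_1\cdot u_1+c_2\cdot u_2$ is constant and odd on $X_0'$, hence zero, and so $c_1,c_2\neq0$. Here $u_2$ is a multiple of $N(u_1)$, where $N(y)$ is $\nabla Q(y)$ rotated by a right angle. By homogeneity we get the polynomial identity
\[
(c_1\cdot y)^r\,Q(N(y))=(c_2\cdot N(y))^r\,Q(y).
\]
The binary forms $Q(N(y))$ and $c_2\cdot N(y)$ are coprime. For at a common zero $y\neq0$, the vector $N(y)\neq0$ would be a complex multiple of a real zero of $Q$. Thus $Q(N(y))$, which has degree $r(r-1)>r$, divides $Q(y)$. This is a contradiction.
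\end{proof}

\section{The resonance equations}\label{sec:resonance}

In this section $\ga$ is admissible and $\ga_0=0$. Definition~\ref{def:adm}(a) and $k\geq2$ imply that
\begin{equation}\label{eq:nonflat}
\text{no difference $\ga_i-\ga_l$, $i\neq l$, lies in an affine hyperplane.}
\end{equation}
By analyticity, the derivatives of any $n$ such differences at $t_1,\ldots,t_n$ are linearly independent for almost every $(t_1,\ldots,t_n)$.

Given $t_0\in I$, put $\be_i(t)=\ga_i(t)-\ga_i(t_0)$. For $u=(u_1,\ldots,u_k)$ with $u_i:\R^n\to\R^n$, define
\[
L_tu(x):=\sum_{i=1}^k\ga_i'(t)\cdot u_i(x+\be_i(t)).
\]
With $u_i(x)=\xi_i(x+\ga_i(t_0))$, the second equation in \eqref{eq:res} becomes $L_tu(x)=0$.

\begin{lem}[Smooth solutions]\label{lem:smooth}
There is $d=d(\ga,t_0)$ with the following property. Let $B$ be a ball and let $u$ be smooth on $2B$. If $L_tu=0$ on $B$ along a sequence $t\to t_0$, $t\neq t_0$, then $u$ is a polynomial of degree less than $d$ on $B$.
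\end{lem}

\begin{proof}
All $t$-derivatives of $L_tu(x)$ vanish at $t_0$. That is, $\sum_iq_{j,i}(\partial)\cdot u_i=0$ on $B$ for all $j\geq0$, where
\[
q_{j,i}(z)=\partial_t^j\big(\ga_i'(t)e^{z\cdot\be_i(t)}\big)\big|_{t=t_0}.
\]
We claim that the matrix $(q_{j,i}(z))$, which has $kn$ columns, has rank $kn$ at every $z\in\C^n\setminus\{0\}$. A non-zero vector $(c_i)$ in its kernel would give a relation $\sum_ia_ie^{\phi_i}\equiv0$ with $a_i=c_i\cdot\ga_i'$ and $\phi_i=z\cdot\be_i$. These functions are algebraic. By \eqref{eq:nonflat}, the $a_i$ are not all zero and the differences $\phi_i-\phi_l$ are non-constant. Take a shortest non-trivial relation among the $e^{\phi_i}$ with algebraic coefficients, divide by one term and differentiate. The resulting shorter relation must be trivial, so some $e^{\phi_i-\phi_l}$ is algebraic. This is impossible, as $\phi_i-\phi_l$ has a pole on its Riemann surface.

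By the Nullstellensatz, the maximal minors of the matrix generate an ideal containing all monomials of some degree $d$. By Cramer's rule, each minor annihilates $u$ as a differential operator.
\end{proof}

\begin{prop}[Measurable solutions]\label{prop:measurable}
Let $\xi_0,\ldots,\xi_k:\R^n\to\R^n$ be bounded Borel maps satisfying \eqref{eq:res} for all $(x,t)$ in a set $\Om$ of positive measure. Then $(\xi_i(x+\ga_i(t)))_{i=0}^k\in\Ga$ for some $(x,t)\in\Om$.
\end{prop}

\begin{proof}
We may assume that $\Om$ is compact. Write $\Om_t$ for its slices, and $\tau_wu=u(\cdot+w)$. For each $t_0$ define $u$ and $L_t$ as above, so that $L_tu=0$ on $\Om_t$.

\emph{Step 1: a random operator.} Let $N=kn$ and $t_j=t_0+hs_j$ for $1\leq j\leq N$. Here $h>0$ is small and the $s_j$ are independent and uniform on $[-1,1]$. The operators $L_{t_1},\ldots,L_{t_N}$ form an $N\times N$ matrix whose entries are multiples of translations, and so commute. Its determinant is $\sum_\pi a_\pi\tau_{w_\pi}$, where $\pi$ runs over the maps $\{1,\ldots,N\}\to\{1,\ldots,k\}$ that take each value $n$ times, and
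\[
a_\pi=\pm\prod_{i=1}^k\det\big(\ga_i'(t_j):\pi(j)=i\big),\qquad w_\pi=\sum_{j=1}^N\be_{\pi(j)}(t_j).
\]
Almost surely all $a_\pi\neq0$. Fix $\pi_0$, and let $\cR$ be the product of $n$ independent copies of the operator $-\sum_{\pi\neq\pi_0}(a_\pi/a_{\pi_0})\tau_{w_\pi-w_{\pi_0}}$. Then
\[
\cR=\sum_{\al=1}^Jb_\al\tau_{w_\al},\qquad J=J(k,n),\quad |w_\al|=O(h).
\]
The operator $\cR$ has two properties.

First, each $w_\al$ has an absolutely continuous distribution. Indeed, conditionally on all but $n$ of the parameters, it is a constant plus a sum of $n$ independent terms of the form $(\ga_i-\ga_l)(t_j)$ with $i\neq l$. The Jacobian of this sum is non-zero almost everywhere.

Second, by Cramer's rule, $u-\cR u$ is a combination of a bounded number of functions $\tau_{w'}L_{t'}u$. Here $w'$ and $t'$ are random, each $t'$ is one of the parameters $t_j$ of one of the copies, and $|w'|=O(h)$. So $\cR u(x)=u(x)$ whenever all the points $(x+w',t')$ lie in $\Om$.

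\emph{Step 2: the base point.} Fix $\eps>0$ so small that $k\eps'+2\eps<1$, where $\eps'=2(J+1)\eps$. For fixed values of the $s_j$, the maps $(x,t_0)\mapsto(x+w',t')$ and $(x,t_0)\mapsto(x+w_\al,t_0)$ preserve measure and move points by $O(h)$. Approximating $\1_\Om$ in $L^1$ by continuous functions, we see that each of them sends only a set of measure $o(1)$ out of $\Om$ as $h\to0$, uniformly in the $s_j$. Hence
\[
\Om':=\{(x,t_0)\in\Om:\ \PP(\cR u(x)\neq u(x))\leq\eps\}
\]
satisfies $|\Om\setminus\Om'|=o(1)$. Moreover, for small $h$, a set of positive measure of points $(x_0,t_0)\in\Om'$ satisfies
\begin{equation}\label{eq:good}
\sum_{\al=1}^J\PP(x+w_\al\notin Z)<\eps\quad\text{at }x=x_0,\qquad\text{where }Z:=\Om'_{t_0}.
\end{equation}
Fix such an $h$ and such a point. We may also require that $(x_0,t_0)$ is a density point of $\Om$ and that $x_0$ is a density point of $Z$. By Lusin's theorem for the map $t\mapsto\1_{\Om_t}\in L^1$, we may further require that $|\Om_{t_0}\setminus\Om_t|\to0$ along a sequence $t\to t_0$, $t\neq t_0$. By absolute continuity, \eqref{eq:good} holds for \emph{all} $x$ in a ball $4B$ centered at $x_0$.

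\emph{Step 3: self-correction.} Let $x\in4B$ and let $\cR'$ be an independent copy of $\cR$. By \eqref{eq:good} and the definition of $Z$, we have $\cR'u(x)=\cR'\cR u(x)$ with probability at least $1-(J+1)\eps$. Since $\cR$ and $\cR'$ commute, $\cR u(x)=\cR'u(x)$ with probability at least $1-\eps'$. So there is a value $\tilde u(x)$ which $\cR u(x)$ takes with probability at least $1-\eps'>1/2$. The function $\tilde u$ is the coordinatewise median of $\cR u$, so it is measurable and bounded on $4B$. It agrees with $u$ on $Z\cap4B$.

Let $x\in3B$, and let $t$ be a late term of the sequence from Step 2. By \eqref{eq:good} and absolute continuity, all the points $x+w_\al$ lie in $\Om_t$ with probability at least $1-2\eps$, uniformly in $x$. Thus, with probability at least $1-k\eps'-2\eps>0$,
\[
L_t\tilde u(x)=L_t\cR u(x)=\cR L_tu(x)=0.
\]
The left side is not random, so $L_t\tilde u=0$ on $3B$. Lemma~\ref{lem:smooth} applies to the mollifications of $\tilde u$. Hence $\tilde u$ agrees with a polynomial almost everywhere on $B$.

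\emph{Step 4: conclusion.} We have found polynomial maps $P_1,\ldots,P_k$ with $\xi_i=P_i$ almost everywhere on $\ga_i(t_0)+(Z\cap B)$. The point $(x_0,t_0)$ is a density point of $\Om$ and of each of the sets $\{(x,t):x+\be_i(t)\in Z\cap B\}$. So $\xi_i(x+\ga_i(t))=P_i(x+\ga_i(t))$ for $1\leq i\leq k$ on a set $\Om''\subs\Om$ of positive measure.

By analyticity, the $P_i$ satisfy the second equation in \eqref{eq:res} identically. The sum $\sum_{i\geq1}P_i(x+\ga_i(t))$ equals $-\xi_0(x)$ on $\Om''$. Its $t$-derivative therefore vanishes almost everywhere on $\Om''$, and hence identically, so the sum is a polynomial $-P_0(x)$. Thus $(P_0,\ldots,P_k)$ solves \eqref{eq:res}. If it were not constant, a suitable derivative in $x$ would be a non-constant affine solution. So it is an element of $\Ga$.
\end{proof}

\section{The high-frequency estimate}

Let $\ga$ be admissible and $\chi\in C_c^\infty(I)$. For bounded functions $f=(f_0,\ldots,f_k)$ on $\T^n=\R^n/\Z^n$, put
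\[
\La(f):=\int_{\T^n}\int_I\prod_{i=0}^kf_i(x+\ga_i(t))\,\chi(t)\,dt\,dx.
\]
The norm $\|\cdot\|$ of such a form is its supremum in absolute value over $\|f_i\|_\infty\leq1$.

Let $W=\Ga^\perp\subs(\R^n)^{k+1}$, and write $\tau_wf=(f_i(\cdot+w_i))_i$. Fix an even Schwartz function $\psi$ on $W$ with $\widehat\psi(\xi)=1$ for $|\xi|\leq1$ and $\widehat\psi(\xi)=0$ for $|\xi|\geq2$. Define
\[
\La^R(f):=\int_W\La(\tau_{w/R}f)\,\psi(w)\,dw.
\]
The Fourier expansion of $\La$ involves the frequencies $\xi=(\xi_0,\ldots,\xi_k)$ with $\sum\xi_i=0$. Passing to $\La^R$ inserts a factor which is $1$ if $\dist(\xi,\Ga)\leq R$ and $0$ if $\dist(\xi,\Ga)\geq2R$.

\begin{thm}\label{thm:smoothing}
We have $\|\La-\La^{2^j}\|\to0$ as $j\to\infty$. Consequently $\|\La-\La\circ\tau_w\|\to0$ as $w\to0$ in $W$.
\end{thm}

The second statement follows from the first because translation is continuous on $L^1(W)$. We prove the first by induction on $k$, and we assume $\ga_0=0$.

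By \eqref{eq:nonflat}, analyticity and van der Corput's lemma \cite[Chapter VIII]{Stein}, for each $\chi_1\in C_c^\infty(I)$ there is $c>0$ with
\begin{equation}\label{eq:decay}
\Big|\int e\big(\xi\cdot(\ga_i(t)-\ga_l(t))\big)\chi_1(t)\,dt\Big|\lesssim(1+|\xi|)^{-c}\qquad(i\neq l).
\end{equation}

The induction hypothesis enters through the following fact, where $\rightharpoonup$ denotes weak-$*$ convergence in $L^\infty$. If $g_i^\nu\rightharpoonup g_i$ on $\T^n$ for $1\leq i\leq k$, then
\begin{equation}\label{eq:weak}
\prod_{i=1}^kg_i^\nu(x+\ga_i(t))\ \rightharpoonup\ \prod_{i=1}^kg_i(x+\ga_i(t))\qquad\text{on }\T^n\times I.
\end{equation}
To see this, test against $e(q\cdot x)\chi_1(t)$ with $q\in\Z^n$, and absorb the character into $g_1^\nu$ and $\chi_1$. What remains is the form associated with the curve $(\ga_1,\ldots,\ga_k)$. By Definition~\ref{def:adm}(a), this curve has no non-zero constant solutions. So its form is a norm limit of forms that depend on only finitely many Fourier coefficients. This follows from \eqref{eq:decay} if $k=2$, and from the induction hypothesis if $k\geq3$.

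\subsection{Defect measures.}
We recall a standard construction; cf.\ \cite{Gerard,Tartar}.

\begin{lem}\label{lem:defect}
Let $R_\nu\to\infty$, and let $u^\nu$ be functions on an open set $U\subs\R^d$ with $|u^\nu|\leq1$ and $|\nabla u^\nu|\leq CR_\nu$. After passing to a subsequence, there is a measurable family of positive measures $\mu_y$ on $\R^d$, of mass at most one, such that locally on $U$
\[
u^\nu(y+a/R_\nu)\,\overline{u^\nu(y)}\ \rightharpoonup\ \int e(a\cdot\xi)\,d\mu_y(\xi)\qquad\text{for all }a\in\R^d.
\]
If the measures of two such sequences $u_1^\nu,u_2^\nu$ are mutually singular for almost every $y$, then $u_1^\nu\overline{u_2^\nu}\rightharpoonup0$.
\end{lem}

\begin{proof}
Treat two sequences at once. The products $u_i^\nu(y+a/R_\nu)\overline{u_l^\nu(y)}$ are uniformly Lipschitz in $a$. So along a subsequence they have weak limits $\Psi_{il}(y,a)$ for all $a$, and these may be taken Lipschitz in $a$. Then $u_i^\nu(y+a/R_\nu)\overline{u_l^\nu(y+b/R_\nu)}\rightharpoonup\Psi_{il}(y,a-b)$. Hence, for almost every $y$, the matrix $(\Psi_{il}(y,a))$ is a positive-definite function of $a$. By Bochner's theorem it is the Fourier transform of a positive semidefinite matrix of measures. The off-diagonal entry is absolutely continuous with respect to both diagonal entries, so it vanishes when these are mutually singular.
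\end{proof}

If $U=\R^d$ and $\widehat{u^\nu}$ is supported in $R_\nu K$ with $K$ compact, then almost every $\mu_y$ is supported in $K$. This follows by integrating in $a$ against Schwartz functions whose Fourier transforms vanish near $K$.

\subsection{A single frequency scale.}

\begin{prop}\label{prop:single}
Let $K_0,\ldots,K_k\subset\R^n$ be compact, with $K_0\times\cdots\times K_k$ disjoint from $\Ga$. Then $\La(f)\to0$ as $R\to\infty$, uniformly over all $\zeta\in\Ga$ and all $f$ with $\|f_i\|_\infty\leq1$ and $\operatorname{supp}\widehat{f_i}\subs\zeta_i+RK_i$.
\end{prop}

\begin{proof}
Suppose that $|\La(f^\nu)|\geq\eta>0$ along a sequence $R=R_\nu\to\infty$. We suppress the index $\nu$. Regard $f_i$ as a function on $\R^n$ and multiply it by $e(-\zeta_i\cdot y)$. Since $\zeta\in\Ga$, this multiplies the integrand of $\La$ by a unimodular constant. Now $\widehat{f_i}$ is supported in $RK_i$, so $|\nabla f_i|\lesssim R$ by Bernstein's inequality. The functions
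\[
g_i(y;a):=f_i(y+a/R)\overline{f_i(y)}
\]
are still periodic in $y$. Let $\mu_{i,y}$ be the defect measures of $f_i$. They are supported in $K_i$.

Put $G(x,t)=\prod_{i=1}^kf_i(x+\ga_i(t))$, for $t$ in a relatively compact interval containing the support of $\chi$. By Taylor's formula,
\[
G\big(x+a/R,\,t+b/R\big)\overline{G(x,t)}=\prod_{i=1}^kg_i\big(x+\ga_i(t);\,a+b\ga_i'(t)\big)+O_{a,b}(R^{-1}).
\]
The $g_i$ are uniformly Lipschitz in their second argument. So we can freeze that argument on short intervals of $t$ and apply \eqref{eq:weak}. It follows that the defect measure $m_{x,t}$ of $G$ is the image of $\bigotimes_{i=1}^k\mu_{i,x+\ga_i(t)}$ under the map
\[
(\xi_1,\ldots,\xi_k)\mapsto\Big(\sum_{i=1}^k\xi_i,\ \sum_{i=1}^k\xi_i\cdot\ga_i'(t)\Big)\in\R^n\times\R.
\]
The defect measure of $\overline{f_0(x)}$, as a function of $(x,t)$, is the image of $\mu_{0,x}$ under $\xi_0\mapsto(-\xi_0,0)$. Since $\La(f)=\iint Gf_0\chi$ does not tend to zero, Lemma~\ref{lem:defect} shows that these two measures fail to be mutually singular on a set of $(x,t)$ of positive measure.

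Let $i\geq1$ and let $\mu^c_{i,y}$ be the non-atomic part of $\mu_{i,y}$. If $\xi\neq\xi'$, then $(\xi-\xi')\cdot\ga_i'(t)\neq0$ for almost every $t$. Apply Fubini's theorem to $\mu^c_{i,y}\otimes\mu^c_{i,y}$, which gives no mass to the diagonal. We find that for almost every $(y,t)$, the measure $\mu^c_{i,y}$ gives no mass to any hyperplane orthogonal to $\ga_i'(t)$. So for almost every $(x,t)$, only the atomic parts of the factors contribute to the restriction of $m_{x,t}$ to $\R^n\times\{0\}$.

Therefore, for a set of $(x,t)$ of positive measure, there are atoms $\xi_i$ of $\mu_{i,x+\ga_i(t)}$, $0\leq i\leq k$, with $\sum\xi_i=0$ and $\sum\xi_i\cdot\ga_i'(t)=0$. The atoms of $\mu_{i,y}$ can be listed by countably many Borel functions of $y$. Hence there are Borel maps $\xi_i:\R^n\to K_i$ that satisfy \eqref{eq:res} on a set of positive measure. By Proposition~\ref{prop:measurable}, $K_0\times\cdots\times K_k$ meets $\Ga$. This is a contradiction.
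\end{proof}

\subsection{Summation over the scales.}

\begin{proof}[Proof of Theorem~\ref{thm:smoothing}]
By taking Fej\'er means, we may assume that the $f_i$ are trigonometric polynomials with $\|f_i\|_\infty\leq1$. Put $\La_j=\La^{2^{j+1}}-\La^{2^j}$. It suffices to show that $\sum_{j\geq J}|\La_j(f)|\to0$ as $J\to\infty$, uniformly in $f$.

By Definition~\ref{def:adm}(a) there are linear maps $\varpi_i:\R^n\to\Ga$ with $\varpi_i(\zeta_i)=\zeta$ for all $\zeta\in\Ga$. Let $\si=1/(8k(k+1))$. For each $j$, write the identity as a sum of smooth Fourier multipliers $P_q$, obtained by dilating and translating a fixed bump function. The symbol of $P_q$ is supported in the concentric half of a cube $q$ of side $\kappa2^j$, and the cubes have bounded overlap. We fix $\kappa$ so small that $q$ and all the $\varpi_i(q)$ have diameter less than $\si2^j$. Let $\tilde P_q$ be a similar multiplier supported in $q$, with $P_q\tilde P_q=P_q$. All these operators are uniformly bounded on every $L^p(\T^n)$.

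Call $\mathbf q=(q_0,\ldots,q_k)$ \emph{relevant} if $q_0\times\cdots\times q_k$ contains a point $\xi$ with $\sum\xi_i=0$ and $2^j\leq\dist(\xi,\Ga)\leq2^{j+2}$. Then $\La_j=\sum_{\mathbf q}\La_{j,\mathbf q}$, summed over relevant tuples, where
\[
\La_{j,\mathbf q}(f):=\La_j(P_{q_0}f_0,\ldots,P_{q_k}f_k).
\]
A relevant product of cubes lies within $O(2^j)$ of a point of $\Ga$, and at distance at least $2^{j-1}$ from $\Ga$. It follows that each cube is the $i$-th entry of $O(1)$ relevant tuples, and that $Y_{\mathbf q}:=\bigcup_i\varpi_i(q_i)\subs\Ga$ has diameter $O(2^j)$. A vector of length at least $2^j$ whose $k+1$ components sum to zero has two components of length at least $8\si2^j$. Hence
\begin{equation}\label{eq:twofar}
\text{for every $\zeta\in\Ga$ there are two indices $i$ with $\dist(\zeta_i,q_i)\geq4\si2^j$.}
\end{equation}

\emph{Step 1: one tuple.} After translation by a point of $\Ga$ and scaling by $2^{-j}$, each relevant product lies in one of finitely many fixed products of compact sets disjoint from $\Ga$. Also $\La_j$ is an average of $\La$ over translates of the $f_i$, with a kernel of bounded mass. So Proposition~\ref{prop:single} gives
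\[
\|\La_{j,\mathbf q}\|\leq\eta_j,\qquad\text{where }\eta_j\to0.
\]
Let $i,l,s$ be distinct. By \eqref{eq:decay} and the Sobolev embedding, averaging along $\ga_i-\ga_l$ maps $L^2$ to $L^{p_1}$ for some $p_1>2$. By duality and interpolation it maps $L^p$ to $L^{p'}$ for some $p<2$. Thus $|\La_{j,\mathbf q}(f)|\lesssim\|f_i\|_p\|f_l\|_p$, and trivially $|\La_{j,\mathbf q}(f)|\lesssim\|f_s\|_1$. In both bounds the remaining functions are measured in $L^\infty$.

Put $\theta=(2-p)/4$. Multilinear Riesz--Thorin interpolation between these three bounds, with weights $\theta$, $p/2$ and $\theta$, gives
\[
|\La_{j,\mathbf q}(f)|\lesssim\eta_j^\theta\,\|f_i\|_2\|f_l\|_2\|f_s\|_{1/\theta}\prod_{i'\neq i,l,s}\|f_{i'}\|_\infty.
\]
We apply this to the functions $\tilde P_{q_i}f_i$ and use $\|g\|_{1/\theta}\leq\|g\|_2^{2\theta}\|g\|_\infty^{1-2\theta}$. Writing $a_i=\sum_{\xi\in q_i}|\widehat{f_i}(\xi)|^2$, we obtain
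\begin{equation}\label{eq:onetuple}
|\La_{j,\mathbf q}(f)|\lesssim\eta_j^\theta\,(a_i+a_l)\,a_s^\theta.
\end{equation}

\emph{Step 2: summation.} Consider the finitely supported measure
\[
\mathfrak m:=\sum_{i=0}^k\sum_{\xi\in\Z^n}|\widehat{f_i}(\xi)|^2\,\delta_{\varpi_i(\xi)}
\]
on $\Ga$. Its mass is at most $k+1$. For relevant $\mathbf q$, let $b_{\mathbf q}$ be the maximum over $\zeta\in Y_{\mathbf q}$ of the measure of the open ball $B(\zeta,\si2^j)$, and let $\zeta^{\mathbf q}$ attain it. Then $a_s\leq b_{\mathbf q}$ for every $s$. In \eqref{eq:onetuple} choose the two indices $i,l$ that \eqref{eq:twofar} gives for $\zeta^{\mathbf q}$. This yields
\[
\sum_{j\geq J}|\La_j(f)|\lesssim\sup_{j\geq J}\eta_j^\theta\ \sum_{i=0}^k\sum_{\xi\in\Z^n}|\widehat{f_i}(\xi)|^2\ {\sum_{j,\mathbf q}}'\,b_{\mathbf q}^\theta.
\]
The inner sum is over the relevant tuples with $\xi\in q_i$ and $\dist(\zeta_i^{\mathbf q},q_i)\geq4\si2^j$. It has $O(1)$ terms for each $j$. It remains to show that it is $O(1)$.

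Put $\xi^*=\varpi_i(\xi)$. For every term we have $\xi^*\in Y_{\mathbf q}$ and $|\xi-\xi^*_i|=O(2^j)$. So the terms with $|\xi-\xi_i^*|\geq2\si2^j$ involve only $O(1)$ values of $j$, and they contribute $O(1)$. For the other terms, $|\zeta^{\mathbf q}-\xi^*|\geq2\si2^j$. Let $F(\varrho)=\mathfrak m(B(\xi^*,\varrho))$. The balls of radius $\si2^j$ about $\xi^*$ and $\zeta^{\mathbf q}$ are disjoint, and $b_{\mathbf q}$ is maximal. Hence, for a constant $C$,
\[
F(C2^j)\geq F(\si2^j)+b_{\mathbf q},\qquad F(\si2^j)\leq b_{\mathbf q}.
\]
By concavity,
\[
(2^\theta-1)\,b_{\mathbf q}^\theta\leq F(C2^j)^\theta-F(\si2^j)^\theta.
\]
The right side telescopes with bounded overlap, and $F\leq k+1$. This completes the induction.
\end{proof}

\section{Proofs of the main results}

We use the following consequence of two theorems from ergodic theory. Let $T_1,\ldots,T_k$ be commuting invertible measure-preserving maps of a probability space, and let $\PP(Y)>0$. Then
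\begin{equation}\label{eq:FK}
\lim_{S\to\infty}\frac1S\sum_{s=1}^S\PP(Y\cap T_1^{-s}Y\cap\cdots\cap T_k^{-s}Y)\quad\text{exists and is positive.}
\end{equation}
Existence is due to Tao \cite{Tao}, and positivity to Furstenberg and Katznelson \cite{FK}.

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
Assume $\ga_0=0$, and fix $\chi\geq0$ with $\int\chi=1$. We first show that the count is equicontinuous in the scale. Let $f_0,\ldots,f_k$ be functions on $\R^n$ bounded by $1$, with $f_0$ supported in a unit cube. Put
\[
D(v)=\int_{\R^n}\prod_{i=0}^kf_i(x+v_i)\,dx,\qquad N(s)=\int D(s\ga(t))\chi(t)\,dt,
\]
so that $|D|\leq1$. For $1\leq s\leq2$ and $|w|\leq1$, the numbers $D(s(\ga(t)+w))$ involve the $f_i$ only on a cube of bounded size. So we may cut them off and periodize them with period $sP$, where $P$ is a large constant. Now rescale and apply Theorem~\ref{thm:smoothing} to the admissible curve $\ga/P$. Given $\eta>0$, we get
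\[
\Big|N(s)-\int D\big(s(\ga(t)+w)\big)\chi(t)\,dt\Big|\leq\eta
\]
for all small $w\in W$, uniformly in $s$ and $f$.

Average this against a narrow bump function on $W$. Since $\ga(t)\in W$, we find that $N(s)$ is within $\eta$ of $\int_WD(sv)K(v)\,dv$, for a fixed $K\in C_c^\infty(W)$. Dilation is continuous on $L^1(W)$. Hence there is $\eps=\eps(\eta,\ga,\chi)>0$ such that
\begin{equation}\label{eq:equi}
|N(s)-N(1)|\leq3\eta\qquad(1\leq s\leq1+\eps).
\end{equation}

Choose cubes $B_\nu$ whose sides tend to infinity and in which the density of $A$ tends to $\overline d(A)$. Put
\[
g_\nu(s)=\frac1{|B_\nu|}\int_{B_\nu}\int\prod_{i=0}^k\1_A(x+s\ga_i(t))\,\chi(t)\,dt\,dx.
\]
Let $x$ be uniform in $B_\nu$ and let $t$ have density $\chi$. Consider the random set
\[
\Big\{a\in\Z^k:\ x+\sum_{i=1}^ka_i\ga_i(t)\in A\Big\}.
\]
Along a subsequence, its law converges weakly to a shift-invariant measure on $\{0,1\}^{\Z^k}$. Let $T_i$ be the coordinate shifts, and let $Y$ be the event that the set contains $0$. Then $\PP(Y)=\overline d(A)$, and for each integer $s\geq1$
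\[
g_\nu(s)\to g(s):=\PP(Y\cap T_1^{-s}Y\cap\cdots\cap T_k^{-s}Y).
\]
By \eqref{eq:FK}, the Ces\`aro means of $g$ tend to some $c>0$. Take $\eta=c/12$ and the corresponding $\eps$. The mean of $g$ over the integers in $[\la,(1+\eps)\la]$ also tends to $c$ as $\la\to\infty$. So for all large $\la$, this interval contains an integer $s$ with $g(s)\geq c/2$.

Tile $B_\nu$ by cubes of side $\la$, up to a remainder of relative measure $o(1)$ as $\nu\to\infty$. Applying \eqref{eq:equi}, rescaled by $\la$, to each tile gives
\[
\liminf_{\nu\to\infty}g_\nu(\la)\geq g(s)-3\eta\geq c/4>0.
\]
In particular the integrand of $g_\nu(\la)$ is not identically zero for large $\nu$.
\end{proof}

To pass from a manifold of configurations to a curve, we use the following observation.

\begin{lem}\label{lem:interp}
Given a finite-dimensional space of $1$-forms on $\R^d$, there is a polynomial curve in $\R^d$ along which no non-zero element of the space vanishes identically.
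\end{lem}

\begin{proof}
Choose finitely many points, each with a tangent vector, such that evaluation on them is injective on the space. By Hermite interpolation, some polynomial curve passes through these points with these velocities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:regular} and~\ref{prop:generic}, it suffices to treat a non-resonant $\De_o$. By the implicit function theorem, $\{\Phi=\Phi(\De_o)\}$ is near $\De_o$ the graph of an analytic algebraic map on a ball. Composing with a rescaling of $y\mapsto y/\sqrt{1+|y|^2}$, we get an algebraic chart defined on all of $\R^d$. Lemma~\ref{lem:interp} then gives a curve $v(t)\in H$ with $\Phi(v(t))=\Phi(\De_o)$, along which no $\al_{M,c}$ with $(M,c)\neq0$ vanishes identically.

Put $\ga=(0,v_1,\ldots,v_m)$. The case $M=0$ shows that
\[
\Ga=\{(-m\theta,\theta,\ldots,\theta):\theta\in\R^n\}.
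\]
So Definition~\ref{def:adm}(a) holds and $\ga(t)\perp\Ga$. Let $\xi_i(y)=M_iy+c_i$ solve \eqref{eq:res}. By \eqref{eq:linearpart}, $M_1=\cdots=M_m=M$ and $M_0=-mM$. Subtract from $c_1,\ldots,c_m$ their mean. The second equation in \eqref{eq:res}, at $x=0$, then says that $\al_{M,c}$ vanishes along $v(t)$. Hence $M=0$. So $\ga$ is admissible, and Theorem~\ref{thm:curve} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bourgain}]
Let $\De=\{a_0,\ldots,a_n\}$ with $a_0=0$.

Suppose first that $n\geq3$. We claim that $U\mapsto\sum_{j\geq1}\zeta_j\cdot Ua_j$ is constant on $SO(n)$ only if all $\zeta_j=0$. This function is $\operatorname{tr}(C^TU)$ with $C=\sum\zeta_ja_j^T$. Multiplying $C$ on both sides by rotations, we may assume that it is diagonal, with entries $d_j$. Testing on diagonal matrices $U$ gives $d_j+d_l=0$ for all $j\neq l$. As $n\geq3$, we get $C=0$, which proves the claim. Lemma~\ref{lem:interp}, applied in the Cayley chart of $SO(n)$, now gives a curve $\ga_j(t)=U(t)a_j$ with $\Ga=0$. Theorem~\ref{thm:curve} applies to it.

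Now let $n=2$ and identify $\R^2$ with $\C$. Take $\ga_j(t)=u(t)a_j$, where $u(t)=(1+it)/(1-it)$. With indices modulo $3$,
\[
\Ga=\Big\{\zeta\in\C^3:\ \sum_j\zeta_j=\sum_j\zeta_j\bar a_j=0\Big\}=\C b,\qquad b_j=\bar a_{j+1}-\bar a_{j+2}\neq0.
\]
So Definition~\ref{def:adm}(a) holds and $\ga(t)\perp\Ga$. By \eqref{eq:linearpart}, an affine solution has the form $\xi_j(y)=b_j(\al y+\be\bar y)+c_j$ with $\al,\be\in\C$.

At $x=0$, the first equation in \eqref{eq:res} says that $\al u\sum b_ja_j$ does not depend on $u$. Here $|\sum b_ja_j|$ is four times the area of $\De$, so $\al=0$. The second equation then reads
\[
\operatorname{Re}\Big(i\bar\be u^2\sum_j\bar b_ja_j^2+iu\sum_j\bar c_ja_j\Big)=0\qquad(|u|=1).
\]
Since $\sum\bar b_ja_j^2=\pm\prod_{j<l}(a_j-a_l)\neq0$, we get $\be=0$. Thus $\ga$ is admissible, and Theorem~\ref{thm:curve} completes the proof.
\end{proof}

\end{document}
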